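\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Torelli}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}
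\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bwedge}{{\textstyle\bigwedge}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{On the Ivanov and Putman--Wieland conjectures for $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite-index subgroup of the mapping class group has finite abelianization if it contains a normal subgroup of $p$-power index in the Torelli group, and we prove the Putman--Wieland conjecture for all unbranched covers of a closed surface whose deck group is a $p$-group. Here $p$ is any odd prime and the genus is at least $13$, or at least $5$ if $p\geq 7$. In earlier results the genus had to grow with the complexity of the $p$-group.
\end{abstract}

\section{Introduction}

\subsection{The main results}

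For $b\in\{0,1\}$, write $\Mod_g^b$ for the mapping class group of a compact oriented surface $\Sigma_g^b$ of genus $g$ with $b$ boundary components. Write $\Mod_{g,*}$ for the mapping class group of the closed surface $\Sigma_g$ with one marked point. Each of these groups maps onto $\Sp_{2g}(\Z)$, and the kernels are the Torelli groups $\Torelli_g^b$ and $\Torelli_{g,*}$. Our reference for basic facts about them is \cite{FM}. The lower central series of a group $G$ is denoted $G=\gamma_1G\supseteq\gamma_2G\supseteq\cdots$.

\para{Ivanov's conjecture}
A well-known conjecture of Ivanov \cite{Ivanov} predicts that for $g\geq 3$, all finite-index subgroups of the mapping class group have finite abelianization. Hain \cite{HainTorelli} verified it for subgroups containing the Torelli group. Bridson \cite{Bridson} and Putman \cite{Putman} extended this to subgroups containing the Johnson kernel. Ershov and He \cite{EH} went further and handled the subgroups containing $\gamma_k\Torelli_g^b$, provided that $g\geq 8k-4$. For recent work on the same question for handlebody groups, see \cite{Holden}.

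For a given surface, these results reach only finitely many steps down the lower central series. Our first theorem reaches all the way down, one prime at a time. Call a pair $(g,p)$ with $p$ prime \emph{admissible} if
\[p\geq 7\ \text{ and }\ g\geq 5,\qquad\text{or}\qquad p\in\{3,5\}\ \text{ and }\ g\geq 13.\]

\begin{maintheorem}\label{thm:ivanov}
Let $(g,p)$ be admissible and let $b\in\{0,1\}$. Let $\Gamma$ be a finite-index subgroup of $\Mod_g^b$ that contains a normal subgroup of $\Torelli_g^b$ of $p$-power index. Then $\Gamma$ has finite abelianization. The same holds for $\Mod_{g,*}$.
\end{maintheorem}

\begin{remark}
Theorem~\ref{thm:ivanov} applies to every normal subgroup of $p$-power index in a level $\ell$ subgroup of $\Mod_g^b$, for any $\ell$. So all open subgroups of the pro-$p$ completion of a level subgroup have finite abelianization. It also applies to the kernel of the action of $\Mod_g^1$ on any characteristic $p$-group quotient of $\pi_1(\Sigma_g^1)$. These kernels have trivial intersection.
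\end{remark}

\para{Higher Prym representations}
Let $K$ be a finite-index normal subgroup of $\pi=\pi_1(\Sigma_g,*)$. The stabilizer of $K$ in $\Mod_{g,*}$ acts on $\HH_1(K;\Q)$, the homology of the corresponding cover. Putman and Wieland \cite{PW} conjectured that no nonzero vector has a finite orbit. They showed that this conjecture, stated for surfaces with boundary and punctures, is equivalent to Ivanov's up to a shift in genus.

Markovi\'c \cite{Markovic} found a counterexample in genus $2$. On the positive side, the conjecture follows from work of Looijenga \cite{Looijenga} when $\pi/K$ is abelian. Grunewald, Larsen, Lubotzky and Malestein \cite{GLLM} treated certain covers that extend over a handlebody; their deck groups are generated by fewer than $g$ elements. Landesman and Litt \cite{LL} proved the conjecture when every irreducible representation of $\pi/K$ has dimension less than $g$, and in particular when $|\pi/K|<g^2$. For $p$-groups we can dispense with all such restrictions.

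\begin{maintheorem}\label{thm:pw}
Let $(g,p)$ be admissible and let $K$ be a normal subgroup of $p$-power index in $\pi_1(\Sigma_g,*)$. Then every nonzero vector in $\HH_1(K;\Q)$ has an infinite orbit under the stabilizer of $K$ in $\Mod_{g,*}$.
\end{maintheorem}

\para{Subgroups of the Torelli group}
Both theorems come from the following statement about the Torelli group itself.

\begin{maintheorem}\label{thm:torelli}
Let $(g,p)$ be admissible and let $b\in\{0,1\}$. If $T$ is a normal subgroup of $p$-power index in $\Torelli_g^b$, then the map $\HH_1(T;\Q)\to\HH_1(\Torelli_g^b;\Q)$ is an isomorphism.
\end{maintheorem}

\para{Finite $p$-group quotients}
Theorem~\ref{thm:torelli} is in turn a consequence of a bound on nilpotency classes. Ershov and He \cite{EH} proved that $\Torelli_g^b/[\gamma_k\Torelli_g^b,\gamma_k\Torelli_g^b]$ is nilpotent for $g\geq 8k-4$, and they derived their case of Ivanov's conjecture from this. We prove a pro-$p$ version in which $g$ does not depend on $k$.

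\begin{maintheorem}\label{thm:class}
Let $(g,p)$ be admissible and let $b\in\{0,1\}$. For each $k\geq 2$ there is some $c$ with the following property: if $P$ is a finite $p$-group quotient of $\Torelli_g^b$ and $\gamma_kP$ is abelian, then $\gamma_cP=1$.
\end{maintheorem}

\begin{remark}
We do not prove either conjecture in full. Our argument leaves out $p=2$, small genus, nilpotent quotients whose order involves several primes, and branched covers.
\end{remark}

\subsection{Outline of the proof}\label{sec:outline}

\para{Initial reductions}
The surjections $\Mod_g^1\to\Mod_{g,*}\to\Mod_g^0$ restrict to surjections of Torelli groups. By taking preimages, we see that Theorems~\ref{thm:ivanov} and~\ref{thm:class} need only be proved for $\Sigma_g^1$.

\para{Commuting elements and general position}
Our starting point is the proof by Church, Ershov and Putman \cite{CEP} that $\gamma_k\Torelli_g^b$ is finitely generated in a stable range. It has two steps. First, commuting elements of small support force the characters that obstruct finite generation to lie in a finite union of linear subspaces. Second, these characters are permuted by a Zariski-irreducible group of automorphisms, so each orbit lies in just one of the subspaces. An obstructing character therefore kills all elements of small support. If those elements span $\gamma_k/\gamma_{k+1}$ rationally, then the character is zero.

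Two things keep this argument from applying to our problem. The representations that matter to us have finite image, so their orbits are finite and irreducibility says nothing. Also, once $k$ is large compared with $g$, elements of small support cannot be expected to span.

\para{Reduction modulo $p$}
We deal with the first difficulty by passing to a graded Lie algebra $\cL$ over $\overline{\F}_p$ that maps onto the one attached to the lower central series of $\Torelli_g^1$. Theorem~\ref{thm:class} will follow once each tail $\cL_{\geq k}$ is known to have finite-dimensional abelianization. The obstruction to this is a characteristic variety, which takes over the role of the Bieri--Neumann--Strebel invariant in \cite{CEP}. The connected group $\Sp_{2g}(\overline{\F}_p)$ acts on it. Supports of modules were used for related purposes in characteristic $0$ by Dimca and Papadima \cite{DP}, and as a Lie algebra substitute for the Bieri--Strebel invariant by Bryant and Groves \cite{BG}.

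\para{Automorphisms that raise degree}
We deal with the second difficulty by enlarging the group of automorphisms. The degree one part of $\cL$ is the third exterior power of the homology of the surface. If $y$ is the product of three vectors spanning an isotropic subspace, then $\ad y$ turns out to be locally nilpotent. As with root vectors in a Kac--Moody algebra, it can be exponentiated even in characteristic $p$. The resulting automorphisms do not preserve the grading. Together with the symplectic group they generate an irreducible group, and under this group the orbits of two elements of small support span \emph{all} of $\cL$. The argument of \cite{CEP} then applies in every degree at once.

\para{Outline}
Section~\ref{sec:char} adapts the two steps of \cite{CEP} to Lie algebras. Section~\ref{sec:lie} introduces $\cL$, and Section~\ref{sec:exp} constructs its new automorphisms. The main theorems are proved in Section~\ref{sec:proofs}. A reader content with $p\geq 7$ can skip most of Section~\ref{sec:exp}.

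\para{Conventions}
Throughout, $\F$ is an algebraic closure of $\F_p$ with $p$ odd. Vector spaces and Lie algebras are over $\F$ unless we say otherwise.

\section{Preliminaries on characteristic varieties}\label{sec:char}

Let $\fn$ be a finite-dimensional Lie algebra. Its enveloping algebra $U(\fn)$ is a Noetherian domain whose associated graded ring is the ring of polynomial functions on $\fn^*$. The \emph{characteristic variety} $\Ch(M)\subseteq\fn^*$ of a finitely generated $U(\fn)$-module $M$ is the support of $\gr M$ for a good filtration of $M$. We use the following standard facts, which hold in any characteristic; see \cite[Appendix D]{HTT}.
\begin{itemize}
\item $\Ch(M)$ does not depend on the good filtration.
\item If $M'\subseteq M$ is a submodule, then $\Ch(M)=\Ch(M')\cup\Ch(M/M')$.
\item For $x\in\fn$, we have $\Ch(U(\fn)/U(\fn)x)=\{\xi\mid\xi(x)=0\}$.
\item If $\Ch(M)\subseteq\{0\}$, then $M$ is finite-dimensional.
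\end{itemize}

Now let $\cL=\bigoplus_{j\geq1}\cL(j)$ be a graded Lie algebra generated by the finite-dimensional space $\cL(1)$. Fix $k\geq 2$ and put
\begin{equation}\label{eq:nM}
\cL_{\geq k}=\bigoplus_{j\geq k}\cL(j),\qquad \fn=\cL/\cL_{\geq k},\qquad M=\cL_{\geq k}/[\cL_{\geq k},\cL_{\geq k}].
\end{equation}
The adjoint action makes $M$ a $U(\fn)$-module, generated by the image of $\cL(k)$. We write $\bar x\in\fn$ for the image of $x\in\cL$, and we view elements of $\fn^*$ as linear functions on $\cL$. An automorphism $\gamma$ of $\cL$ with $\gamma(\cL_{\geq k})=\cL_{\geq k}$ induces compatible automorphisms of $\fn$ and $M$, and hence preserves $\Ch(M)$. It need not preserve the grading.

\para{Commuting elements}
The next lemma is a Lie algebra form of the commutation criterion used in \cite{EH} and \cite{CEP}.

\begin{lemma}\label{lem:commute}
Let $x_1,\ldots,x_r$ generate $\cL$, with $\bar x_1\neq0$. Suppose that for each $i\geq2$ there is some $j(i)<i$ with $[x_{j(i)},x_i]=0$. Then
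\[\Ch(M)\subseteq\bigcup_{i=2}^r\{\xi\mid\xi(x_{j(i)})=0\}.\]
\end{lemma}

\begin{proof}
Let $J$ be the augmentation ideal of $U(\cL)$ and let $\cA=U(\fn)\otimes_{U(\cL)}J$. Write $dx=1\otimes x$ for $x\in\cL$. There is an exact sequence of $U(\fn)$-modules
\[0\longrightarrow M\longrightarrow\cA\longrightarrow U(\fn),\]
where the last map takes $dx$ to $\bar x$; see \cite[\S VII.3]{HS}. Let $\cA_i$ be the submodule generated by $dx_1,\ldots,dx_i$, so that $\cA_r=\cA$. For $j=j(i)$ we have
\[\bar x_j\,dx_i-\bar x_i\,dx_j=d[x_j,x_i]=0.\]
Thus $\cA_i/\cA_{i-1}$ is a quotient of $U(\fn)/U(\fn)\bar x_j$. It follows that $\Ch(\cA/\cA_1)$ lies in the stated union. Finally, if $u\,dx_1\in M$, then $u\bar x_1=0$ and so $u=0$. Hence $M$ embeds in $\cA/\cA_1$.
\end{proof}

\para{General position}
The \emph{commuting graph} of a subset $Z\subseteq\cL$ has vertex set $Z$, with edges joining elements whose bracket is zero. The proof below is the irreducibility argument of \cite[\S3]{CEP}.

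\begin{proposition}\label{prop:general}
Let $\cG$ be a group of automorphisms of $\cL$ that preserves $\cL_{\geq k}$ and has Zariski-irreducible image in $\GL(\fn)$. Let $z\in\cL$. Suppose that there is a finite subset $Z$ of the orbit $\cG z$ such that the following hold.
\begin{enumerate}
\item The commuting graph of $Z$ is connected.
\item Each member of some finite generating set of $\cL$ commutes with an element of $Z$.
\end{enumerate}
Then $\xi(z)=0$ for all $\xi\in\Ch(M)$.
\end{proposition}

\begin{proof}
We may assume $\bar z\neq0$, in which case all elements of $Z$ have nonzero image in $\fn$. List the elements of $Z$ so that each one after the first commutes with an earlier one, and then append the generating set. By Lemma~\ref{lem:commute}, each element of $\Ch(M)$ vanishes on some element of $Z$.

Fix $\xi\in\Ch(M)$. Since $\xi\circ\gamma\in\Ch(M)$ for all $\gamma\in\cG$, we get
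\[\cG=\bigcup_{z'\in Z}\{\gamma\in\cG\mid\xi(\gamma z')=0\}.\]
These finitely many sets are closed in the topology pulled back from $\GL(\fn)$, so one of them is all of $\cG$. As $z$ lies in the orbit of the corresponding $z'$, we conclude that $\xi(z)=0$.
\end{proof}

\section{The Lie algebra of tripods}\label{sec:lie}

Assume from now on that $g\geq5$. We define $\cL$ in \S\ref{sec:def}, relate it to the Torelli group in \S\ref{sec:compare}, and study its most important subalgebra in \S\ref{sec:isotropic}.

\subsection{Definition and first relations}\label{sec:def}

Let $H=\HH_1(\Sigma_g^1;\F)$. Fix a symplectic basis $a_1,b_1,\ldots,a_g,b_g$ coming from the integral homology, with $\pair{a_i}{b_i}=1$. We say that $a_i$ and $b_i$ have \emph{index} $i$, and we set $\omega_i=a_i\wedge b_i$.

Put $V=\bwedge^3H$. A \emph{tripod} is an element $u_1\wedge u_2\wedge u_3\in V$, and it is a \emph{monomial} if the $u_i$ are distinct basis vectors. Two products of vectors are \emph{orthogonal} if every factor of one is orthogonal to every factor of the other. We identify $\bwedge^2V$ with the degree two part of the free Lie algebra on $V$.

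\begin{definition}
Let $R\subseteq\bwedge^2V$ be the span of the $\Sp(H)$-orbits of
\[r_1=[a_1\wedge\omega_2,\ a_3\wedge\omega_4]\qquad\text{and}\qquad r_2=[a_1\wedge\omega_2,\ a_3\wedge(\omega_1+\omega_2)].\]
Let $\cL$ be the quotient of the free Lie algebra on $V$ by the ideal generated by $R$.
\end{definition}

The group $\Sp(H)$ acts on $\cL$ by graded automorphisms, and its Lie algebra $\mathfrak{sp}(H)$ acts by derivations. The definition is modeled on Hain's quadratic presentation \cite{HainInf} of the Malcev Lie algebra of the Torelli group, but we will not use his theorem.

\begin{lemma}\label{lem:relations}
The following hold in $\cL$.
\begin{enumerate}
\item[(a)] Orthogonal tripods commute.
\item[(b)] Let $\alpha=u_1\wedge u_2$ and $\beta=u_1'\wedge u_2'$ be orthogonal. There is some $\tau\in\cL(2)$ such that $[\alpha\wedge e,\beta\wedge f]=\pair{e}{f}\,\tau$ for all $e\in H$ orthogonal to $\beta$ and all $f\in H$ orthogonal to $\alpha$.
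\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the tuples $(u_1,u_2,u_3,u_1',u_2',u_3')$ in which the $u_i$ are linearly independent and each $u_j'$ is orthogonal to each $u_i$. They form a vector bundle over an irreducible variety, and hence an irreducible variety. On a nonempty open subset, all six vectors are independent and neither triple spans an isotropic subspace. For such a tuple, Witt's theorem gives an element of $\Sp(H)$ taking the two tripods to multiples of $a_1\wedge\omega_2$ and $a_3\wedge\omega_4$. So the bracket vanishes on a dense subset, and therefore everywhere.

(b) By (a), the bilinear map $B(e,f)=[\alpha\wedge e,\beta\wedge f]$ vanishes when $\pair{e}{f}=0$. Consequently the ratio $B(e,f)/\pair{e}{f}$, where defined, does not change if we vary only $e$ or only $f$. Given two pairs $(e,f)$ and $(e',f')$ at which it is defined, choose $e''$ orthogonal to $\beta$ that pairs nontrivially with both $f$ and $f'$. Passing through $(e'',f)$ and $(e'',f')$ shows that the two ratios agree.
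\end{proof}

\subsection{Comparison with the Torelli group}\label{sec:compare}

\para{Johnson's theorems}
We need the following results of Johnson, taken from \cite{J2}, \cite{J3} and \cite{J1} respectively.

\begin{theorem}[Johnson]\label{thm:johnson}
Let $g\geq3$.
\begin{enumerate}
\item[(a)] $\Torelli_g^1$ is finitely generated.
\item[(b)] There is a $\Mod_g^1$-equivariant isomorphism $\HH_1(\Torelli_g^1;\Z[\frac12])\cong\bwedge^3\HH_1(\Sigma_g^1;\Z[\frac12])$.
\item[(c)] Consider a bounding pair of curves with homology class $u$. Let $u_1,v_1,\ldots,u_h,v_h$ be a symplectic basis for a maximal symplectic subgroup of the homology of the subsurface that they cobound. The isomorphism in (b) takes the bounding pair map to $\pm u\wedge\sum_i u_i\wedge v_i$.
\end{enumerate}
\end{theorem}

Let $\gr\Torelli_g^1=\bigoplus_j\gamma_j\Torelli_g^1/\gamma_{j+1}\Torelli_g^1$. This Lie ring is generated in degree one, and $\Sp_{2g}(\Z)$ acts on it.

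\begin{proposition}\label{prop:surject}
There is a surjection of graded Lie algebras $\cL\to(\gr\Torelli_g^1)\otimes\F$.
\end{proposition}

\begin{proof}
Since $p$ is odd, the degree one part of the target is $V$. Let $R'\subseteq\bwedge^2V$ be the kernel of the bracket of the target. We must show that $R\subseteq R'$.

First, $r_1,r_2\in R'$. Indeed, let $S$ be a subsurface of genus $2$ with one boundary component and with homology spanned by $a_1,b_1,a_2,b_2$. It supports a bounding pair map with class $a_1\wedge\omega_2$. The class $a_3\wedge\omega_4$ is represented by a bounding pair map in a second such subsurface disjoint from $S$. The class $a_3\wedge(\omega_1+\omega_2)$ is represented by a bounding pair that cobounds a genus $2$ subsurface containing $S$ in its interior. Both of these maps commute with the first one.

It remains to see that $R'$, which is invariant under $\Sp_{2g}(\Z)$, is invariant under $\Sp(H)$. For an integral class $v$ and $t\in\F$, let $T_v(t)$ be the transvection $u\mapsto u+t\pair{v}{u}v$. Because $T_v(t)-1$ has rank at most one, the action of $T_v(t)$ on $V$ is a polynomial of degree at most $1$ in $t$. Its action on $\bwedge^2V$ thus has degree at most $2$. It preserves $R'$ for all $t\in\F_p$, which is at least three values, and hence for all $t\in\F$. These transvections generate $\Sp(H)$: the root subgroups are given by $T_v(t)$ and $T_{v+v'}(t)T_v(-t)T_{v'}(-t)$, where $v$ and $v'$ are distinct orthogonal basis vectors.
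\end{proof}

\subsection{Isotropic tripods}\label{sec:isotropic}

A tripod is \emph{isotropic} if its factors are pairwise orthogonal. Every isotropic tripod is a multiple of an $\Sp(H)$-translate of $a_1\wedge a_2\wedge a_3$. Let $Y\subseteq V$ be the span of the isotropic tripods and let $\cY$ be the subalgebra of $\cL$ generated by $Y$. This subalgebra is nearly everything.

\begin{proposition}\label{prop:span}
Let $z_0=[a_1\wedge\omega_2,\ b_1\wedge\omega_2]$. Then $\cL=V+\cY+\F z_0$.
\end{proposition}

\begin{proof}
The proof has three steps.

\smallskip\noindent\emph{Step 1: $V/Y\cong H$.}
Up to sign, a monomial that is not isotropic equals $u\wedge\omega_i$ for a basis vector $u$ of index different from $i$. Suppose that $i$, $j$ and the index of $u$ are distinct. Expanding the isotropic tripod $u\wedge(a_i+a_j)\wedge(b_i-b_j)$ gives
\begin{equation}\label{eq:difference}
u\wedge(\omega_i-\omega_j)\in Y.
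\end{equation}
So $V/Y$ has dimension at most $2g$. The contraction $V\to H$ is $\Sp(H)$-equivariant, kills $Y$, and takes $u\wedge\omega_i$ to $u$. It therefore induces an isomorphism $V/Y\cong H$.

\smallskip\noindent\emph{Step 2: $\cY$ is an ideal.}
It suffices to show that $[Y,V]\subseteq[Y,Y]$. By symmetry and Step 1, we need only consider the bracket of $y=a_1\wedge a_2\wedge a_3$ with $u\wedge\omega_j$, where $u$ is a basis vector and $j\in\{4,5\}$. This bracket is zero by Lemma~\ref{lem:relations}(a) unless $u\in\{b_1,b_2,b_3\}$. By symmetry again, take $u=b_1$ and $j=4$.

Apply Lemma~\ref{lem:relations}(b) with $\alpha=a_2\wedge a_3$ and $\beta=\omega_4$, once for $(e,f)=(a_1,b_1)$ and once for $(e,f)=(b_2,a_2)$. This gives the first equality in
\begin{align*}
[y,\ b_1\wedge\omega_4]&=[a_3\wedge\omega_2,\ a_2\wedge\omega_4]\\
&=-[a_3\wedge\omega_4,\ a_2\wedge\omega_4]\\
&=-[a_3\wedge(\omega_4-\omega_1),\ a_2\wedge(\omega_4-\omega_5)].
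\end{align*}
The second equality is the relation $r_2$ with its indices permuted. The third holds because the three added terms are brackets of orthogonal tripods. The last expression lies in $[Y,Y]$ by \eqref{eq:difference}.

\smallskip\noindent\emph{Step 3: the quotient.}
The Lie algebra $\cL/\cY$ is generated by $V/Y=H$. By $r_1$ we have $[a_1,a_3]=0$ in it. Using the action of $\Sp(H)$, we see that any two orthogonal vectors of $H$ commute. In particular $[a_i+a_j,b_i-b_j]=0$ for $i\neq j$, so $[a_i,b_i]$ is independent of $i$. This element spans the degree two part and is the image of $z_0$. It commutes with each basis vector $u$, since we can choose $i$ different from the index of $u$. Thus $\cL/\cY$ vanishes in degrees at least $3$, and the proposition follows.
\end{proof}

\section{Exponentiating an isotropic tripod}\label{sec:exp}

In this section $(g,p)$ is admissible, $y=a_1\wedge a_2\wedge a_3$, and $D=\ad y$. Our goal is the following.

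\begin{theorem}\label{thm:exp}
There are linear maps $D_2\colon V\to\cL(3)$ and $D_3\colon V\to\cL(4)$ such that for each $t\in\F$, the formula
\[\theta_t(x)=x+tDx+t^2D_2x+t^3D_3x\qquad(x\in V)\]
extends to an automorphism of $\cL$. Moreover, $\theta_s\theta_t=\theta_{s+t}$.
\end{theorem}

We prove in \S\ref{sec:nilpotence} that $D^4V=0$. We then define $\theta_t$ on $V$ in \S\ref{sec:generators} and check in \S\ref{sec:relations} that it respects the relations.

\subsection{Nilpotence}\label{sec:nilpotence}

\para{Notation}
Let $H_0$ be the span of the basis vectors of index at most $3$, and let $H'=H_0^\perp$. Let $V^d$ be the span of the monomials that contain at most $d$ of the vectors $b_1,b_2,b_3$. Thus $V^3=V$, and $DV^0=0$ by Lemma~\ref{lem:relations}(a).

For $1\leq i\leq3$ and $v\in H'$, define $E_{i,v}\in\mathfrak{sp}(H)$ by
\[E_{i,v}(u)=\pair{v}{u}\,b_i+\pair{b_i}{u}\,v.\]
It takes $a_i$ to $-v$, kills the other basis vectors of $H_0$, and takes $c\in H'$ to $\pair{v}{c}b_i$. In particular $E_{i,v}V^d\subseteq V^{d+1}$. Let $y_{i,v}=-E_{i,v}y\in V^0$. This is the tripod obtained from $y$ by replacing $a_i$ with $v$. Define derivations of $\cL$ by
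\[P_{i,v}=\ad y_{i,v}\qquad\text{and}\qquad E^t_{i,v}=E_{i,v}+tP_{i,v}\quad(t\in\F).\]
When $i$ and $v$ are understood, we write simply $E$, $P$ and $E^t$. We have $DE-ED=P$, and $P$ commutes with $D$. Therefore
\begin{equation}\label{eq:DE}
D^nE=ED^n+nPD^{n-1}\qquad(n\geq1).
\end{equation}

\begin{lemma}\label{lem:nilpotent}
For $0\leq d\leq2$, the space $V^{d+1}$ is spanned by $V^d$ and the spaces $E_{i,v}V^d$. For $0\leq d\leq3$, we have $D^{d+1}V^d=0$.
\end{lemma}

\begin{proof}
Let $x=b_i\wedge u\wedge u'$ be a monomial containing exactly $d+1$ of $b_1,b_2,b_3$, with $i\leq3$. Since $\dim H'\geq4$, there is a nonzero $v\in H'$ orthogonal to $u$ and $u'$. Choose $c\in H'$ with $\pair{v}{c}=1$. Then $c\wedge u\wedge u'\in V^d$. Since $E_{i,v}$ takes $u$ and $u'$ to multiples of $v$, we have $E_{i,v}(c\wedge u\wedge u')\equiv x$ modulo $V^d$. This proves the first claim. The second follows from it and \eqref{eq:DE} by induction on $d$.
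\end{proof}

\subsection{The exponential on generators}\label{sec:generators}

Set $D_n=D^n/n!$ for $0\leq n\leq 3$ with $n<p$. For $p=3$ we still have to define $D_3$.

\para{Frames}
A \emph{hyperbolic pair} is a pair $(v,c)$ of vectors in $H'$ with $\pair{v}{c}=1$. A \emph{frame} is a triple of mutually orthogonal hyperbolic pairs $(v_1,c_1),(v_2,c_2),(v_3,c_3)$. Given a frame and $i,j,l\in\{1,2,3\}$, set
\[w_{ijl}=P_{i,v_1}P_{j,v_2}P_{l,v_3}(c_1\wedge c_2\wedge c_3)\in\cL(4).\]
By Lemma~\ref{lem:relations}(a), the operators $P_{i,v}$ and $P_{j,v'}$ commute whenever $\pair{v}{v'}=0$. In particular, the three operators above commute.

\begin{lemma}\label{lem:frames}
Let $g\geq7$. Then $w_{ijl}$ does not depend on the frame, and it is an alternating function of $(i,j,l)$.
\end{lemma}

\begin{proof}
Write $H'=\Pi_0\oplus\Pi_1\oplus\Pi_2\oplus\Pi_3$, where $\Pi_s$ is spanned by $v_s$ and $c_s$ for $1\leq s\leq3$, and $\Pi_0\neq0$ is the orthogonal complement of these three planes. By Lemma~\ref{lem:relations}(b), the element $P_{l,v_3}(c_1\wedge c_2\wedge c_3)$ is unchanged when $(v_3,c_3)$ is replaced by any hyperbolic pair in $\Pi_0\oplus\Pi_3$. So $\Sp(\Pi_0\oplus\Pi_3)$ fixes $w_{ijl}$. Since the three operators commute, the same goes for $\Sp(\Pi_0\oplus\Pi_1)$ and $\Sp(\Pi_0\oplus\Pi_2)$. These three groups generate $\Sp(H')$, which acts transitively on frames. This proves independence. Permuting the pairs of a frame now shows that $w_{ijl}$ is skew-symmetric, and hence alternating since $p$ is odd.
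\end{proof}

For $p=3$, define $D_3\colon V\to\cL(4)$ by
\[D_3V^2=0\qquad\text{and}\qquad D_3(b_i\wedge b_j\wedge b_l)=w_{ijl}\quad(i,j,l\leq3).\]
For every $p$, we now have a linear map $\theta_t=\sum_{n=0}^3t^nD_n\colon V\to\cL$, and $D_nV^{n-1}=0$ for $1\leq n\leq3$.

\begin{lemma}\label{lem:intertwine}
For all $E=E_{i,v}$ and $x\in V$, we have $\theta_t(Ex)=E^t\theta_t(x)$.
\end{lemma}

\begin{proof}
With the convention $D_4=0$, we must show that
\begin{equation}\label{eq:coefficient}
D_nEx=ED_nx+PD_{n-1}x\qquad(1\leq n\leq4).
\end{equation}
For $n<p$ this follows from \eqref{eq:DE} and $D^4V=0$. That settles $p\geq5$, so assume that $p=3$ and $n\in\{3,4\}$. For $x\in V^1$, all terms of \eqref{eq:coefficient} vanish. Two kinds of monomials remain.

\smallskip\noindent\emph{Case 1: $x=b_j\wedge b_l\wedge u$, where $j,l\leq3$ and $u\notin\{b_1,b_2,b_3\}$.}
Since $D_3x=0$, we need only prove that $D_3Ex=PD_2x$. Choose a frame orthogonal to $u$ and $v$, and put $x'=c_1\wedge c_2\wedge u\in V^0$. Then
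\[x\equiv E_{j,v_1}E_{l,v_2}x'\pmod{V^1}.\]
Applying \eqref{eq:DE} twice and using Lemma~\ref{lem:nilpotent}, we get $D_2x=P_{j,v_1}P_{l,v_2}x'$. Lemma~\ref{lem:relations}(b) gives $P_{i,v}x'=\pair{v}{u}P_{i,v_3}(c_1\wedge c_2\wedge c_3)$. Hence
\[PD_2x=P_{j,v_1}P_{l,v_2}P_{i,v}x'=\pair{v}{u}\,w_{jli}.\]
On the other hand, $Ex\equiv\pair{v}{u}\,b_j\wedge b_l\wedge b_i$ modulo $V^2$. So $D_3Ex=\pair{v}{u}\,w_{jli}$ as well. The lemma is now proved for all $x\in V^2$.

\smallskip\noindent\emph{Case 2: $x=b_1\wedge b_2\wedge b_3$.}
Here $Ex=0$, so we must show that $E^t\theta_t(x)=0$. Choose a frame orthogonal to $v$. Put $E_s=E_{s,v_s}$ for $1\leq s\leq3$ and $x'=c_1\wedge c_2\wedge c_3$. Then $x=E_1E_2E_3x'$. By what we have proved on $V^2$,
\[\theta_t(x)=E_1^tE_2^tE_3^tx'.\]
Since $\pair{v}{v_s}=0$, we have $[E,E_s]=0$ and $[Ey,E_sy]=0$. It follows that
\[[E^t,E_s^t]=[E,E_s]-t\ad([E,E_s]y)+t^2\ad[Ey,E_sy]=0.\]
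Finally $E^tx'=0$, because $v$ is orthogonal to $c_1,c_2,c_3$. Therefore $E^t\theta_t(x)=0$.
\end{proof}

\subsection{The relations}\label{sec:relations}

Fix $t\in\F$ and define $\Theta\colon\bwedge^2V\to\cL$ by $\Theta(x\wedge x')=[\theta_t(x),\theta_t(x')]$.

\begin{lemma}\label{lem:kills}
We have $\Theta(R)=0$.
\end{lemma}

\begin{proof}
Suppose that $x\in V^d$ and $x'\in V^{d'}$ with $d+d'\leq e<p$. Lemma~\ref{lem:nilpotent} and the Leibniz rule give
\[\Theta(x\wedge x')=\sum_{n=0}^{e}\frac{t^n}{n!}D^n[x,x'].\]
So $\Theta(r)=0$ for every $r\in R$ whose terms each contain fewer than $p$ factors from $\{b_1,b_2,b_3\}$. A term contains at most six such factors, so we are done if $p\geq7$.

Assume now that $p\in\{3,5\}$, so $g\geq13$. For $r\in\bwedge^2V$ and $i\leq3$, let $m_i(r)\leq 2$ be the largest number of times that $b_i$ occurs in a term of $r$. Say that $r$ is \emph{supported} on a subspace $W\subseteq H'$ if $r\in\bwedge^2\bwedge^3(H_0\oplus W)$. We will prove the following by induction on $m_1(r)+m_2(r)$.

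\medskip\noindent\emph{Claim.} If $r\in R$ is supported on $W$, and $W^\perp\cap H'$ contains $m_1(r)+m_2(r)$ mutually orthogonal hyperbolic pairs, then $\Theta(r)=0$.

\medskip
If $m_1(r)=m_2(r)=0$, then each term of $r$ contains at most two factors from $\{b_1,b_2,b_3\}$, and the first paragraph applies. Otherwise pick $i\in\{1,2\}$ with $m=m_i(r)>0$, and let $(v,c)$ be one of the hyperbolic pairs. Let $E=E_{i,v}$, and define $F\in\mathfrak{sp}(H)$ by $F(u)=\pair{c}{u}a_i+\pair{a_i}{u}c$.

On $H_0\oplus W$, the map $F$ takes $b_i$ to $c$ and kills $W$ and the other basis vectors of $H_0$. So $Fr$ is obtained from $r$ by replacing one occurrence of $b_i$ with $c$ in all possible ways. Applying $E$ then either turns this $c$ back into $b_i$ or replaces an $a_i$ with $-v$. The first operation contributes the terms of $r$, each multiplied by its number of occurrences of $b_i$. The second contributes terms with at most $m-1$ occurrences of $b_i$.

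Thus both $Fr$ and $r'=EFr-mr$ have $m_i\leq m-1$, and the other $m_j$ have not increased. Both lie in $R$ and are supported on $W+\F v+\F c$. By induction, $\Theta(Fr)=\Theta(r')=0$. Since $E^t$ is a derivation, Lemma~\ref{lem:intertwine} implies that $\Theta E=E^t\Theta$. We conclude that
\[m\,\Theta(r)=E^t\Theta(Fr)-\Theta(r')=0.\]
As $m\in\{1,2\}$ is invertible in $\F$, the claim follows.

To finish, let $r$ lie in the orbit of $r_1$ or $r_2$. Then $r\in\bwedge^2\bwedge^3U$ for a subspace $U\subseteq H$ of dimension at most $6$. So $r$ is supported on the projection $W$ of $U$ to $H'$. This $W$ lies in a symplectic subspace of $H'$ of dimension at most $12$, whose complement in $H'$ contains $g-9\geq4$ mutually orthogonal hyperbolic pairs. By the claim, $\Theta(r)=0$. Such elements span $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
By Lemma~\ref{lem:kills}, the map $\theta_t$ extends to an endomorphism of $\cL$. The identity $\theta_tE=E^t\theta_t$ of Lemma~\ref{lem:intertwine} extends from $V$ to $\cL$ by the Leibniz rule. Also, $\theta_s$ fixes $V^0$ and hence commutes with each $P$. Therefore
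\[\theta_s\theta_tE=\theta_s(E+tP)\theta_t=E^{s+t}\theta_s\theta_t.\]
So the subspace on which $\theta_s\theta_t$ and $\theta_{s+t}$ agree is invariant under all the $E_{i,v}$. It contains $V^0$, so by Lemma~\ref{lem:nilpotent} it contains $V$. This shows that $\theta_s\theta_t=\theta_{s+t}$. Since $\theta_0$ is the identity, each $\theta_t$ is invertible.
\end{proof}

\section{Proofs of Theorems~\ref{thm:ivanov}--\ref{thm:class}}\label{sec:proofs}

Throughout this section, $(g,p)$ is admissible. We first combine the three previous sections into one statement about $\cL$, and then return to groups.

\subsection{The tails of $\cL$}

\begin{theorem}\label{thm:tails}
For all $k\geq2$, the space $\cL_{\geq k}/[\cL_{\geq k},\cL_{\geq k}]$ is finite-dimensional.
\end{theorem}

\begin{proof}
Define $\fn$ and $M$ as in \eqref{eq:nM}, and let
\[S=\{z\in\cL\mid\xi(z)=0\text{ for all }\xi\in\Ch(M)\}.\]
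It is enough to prove that $S=\cL$. Let $\cG$ be the group of automorphisms of $\cL$ generated by $\Sp(H)$ and the $\theta_t$. It preserves $\cL_{\geq k}$, so $S$ is a $\cG$-invariant subspace.

\para{Irreducibility}
Let $X_1$ and $X_2$ be the images in $\GL(\fn)$ of $\Sp(H)$ and of $\{\theta_t\mid t\in\F\}$. Both are subgroups, and both are images of irreducible varieties under morphisms. The image of $\cG$ is the increasing union of the irreducible sets $(X_1X_2)^n$, so it is irreducible.

\para{Elements of small support}
Let $z$ be either $a_1\wedge\omega_2$ or $z_0$. For each two-element set $I\subseteq\{1,\ldots,g\}$, choose a permutation of the indices taking $\{1,2\}$ to $I$, and let $z_I\in\cG z$ be the resulting translate of $z$. It lies in the subalgebra generated by the monomials with indices in $I$. By Lemma~\ref{lem:relations}(a), the elements $z_I$ and $z_{I'}$ commute when $I\cap I'=\emptyset$. The disjointness graph on two-element subsets of $\{1,\ldots,g\}$ is connected since $g\geq5$. A monomial involves at most three indices, so it commutes with some $z_I$. Proposition~\ref{prop:general} now shows that $z\in S$.

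The $\Sp(H)$-orbit of $a_1\wedge\omega_2$ contains all $u\wedge\omega_j$ with $u$ a basis vector of index different from $j$. It also contains $a_1\wedge a_2\wedge(b_2+a_3)$, so its span contains $a_1\wedge a_2\wedge a_3$ and hence $Y$. Thus $V+\F z_0\subseteq S$.

\para{Raising the degree}
For $z\in\cL$, the element $\theta_t(z)$ is a polynomial in $t$. Its linear coefficient is $Dz$, since that coefficient is a derivation of $\cL$ that agrees with $D$ on $V$. If $z\in S$, then all values of this polynomial lie in $S$, so $Dz\in S$. Conjugating by $\Sp(H)$, we get $[Y,S]\subseteq S$. Since $Y\subseteq S$, it follows that $\cY\subseteq S$. By Proposition~\ref{prop:span}, we have $S=\cL$.
\end{proof}

\subsection{The Torelli group}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
We may assume $b=1$. By Theorem~\ref{thm:tails}, there is some $c$ such that $\cL(c)$ is spanned by brackets of homogeneous elements of degree at least $k$. By Proposition~\ref{prop:surject}, the same is true of the degree $c$ part of $(\gr\Torelli_g^1)\otimes\F$, and hence of $(\gr P)\otimes\F$ for every quotient $P$ of $\Torelli_g^1$. If $\gamma_kP$ is abelian, then all these brackets vanish, so $(\gamma_cP/\gamma_{c+1}P)\otimes\F=0$. If $P$ is also a finite $p$-group, then this forces $\gamma_cP=\gamma_{c+1}P$, and so $\gamma_cP=1$.
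\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torelli}]
Write $\Torelli=\Torelli_g^b$. Choose $k\geq2$ with $\gamma_k\Torelli\subseteq T$, and let $c$ be given by Theorem~\ref{thm:class}. The group $A=\HH_1(T;\Z)$ is finitely generated by Theorem~\ref{thm:johnson}(a). For each $r\geq1$, the group $P_r=\Torelli/[T,T]T^{p^r}$ is thus a finite $p$-group, and $\gamma_kP_r$ lies in its abelian subgroup $A/p^rA$. Hence $\gamma_cP_r=1$.

It follows that $(f-1)^{c}A\subseteq p^rA$ for all $f\in\Torelli$ and all $r$, so $f$ acts unipotently on $A\otimes\Q$. It also acts with finite order, since $T$ acts trivially. Therefore $\Torelli$ acts trivially on $\HH_1(T;\Q)$. By the transfer, $\HH_1(\Torelli;\Q)$ is the space of coinvariants of this action, and the theorem follows.
\end{proof}

\subsection{Ivanov's conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:ivanov}]
As explained in \S\ref{sec:outline}, we may assume that $\Gamma\subseteq\Mod_g^1$. Let $T\subseteq\Gamma$ be a normal subgroup of $p$-power index in $\Torelli_g^1$, and let $T'=\Gamma\cap\Torelli_g^1$. In the composition
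\[\HH_1(T;\Q)\longrightarrow\HH_1(T';\Q)\longrightarrow\HH_1(\Torelli_g^1;\Q),\]
the first map is onto, and the composite is an isomorphism by Theorem~\ref{thm:torelli}. So $\HH_1(T';\Q)\cong\bwedge^3\HH_1(\Sigma_g^1;\Q)$ as $\Gamma$-modules.

We finish as in \cite{HainTorelli}. The group $\overline{\Gamma}=\Gamma/T'$ has finite index in $\Sp_{2g}(\Z)$, and there is an exact sequence
\[\big(\bwedge^3\HH_1(\Sigma_g^1;\Q)\big)_{\overline{\Gamma}}\longrightarrow\HH_1(\Gamma;\Q)\longrightarrow\HH_1(\overline{\Gamma};\Q).\]
The left term vanishes because $\overline{\Gamma}$ is Zariski dense in $\Sp_{2g}$, which contains $-1$. The right term vanishes because $\overline{\Gamma}$ has Kazhdan's property (T). Thus $\HH_1(\Gamma;\Q)=0$. Since $\Gamma$ is finitely generated, its abelianization is finite.
\end{proof}

\subsection{The Putman--Wieland conjecture}

The passage from Ivanov's conjecture for a marked surface to the absence of finite orbits is due to Putman and Wieland \cite{PW}. We give a direct argument, since we need to know that it stays within the class of subgroups covered by Theorem~\ref{thm:ivanov}.

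\begin{proof}[Proof of Theorem~\ref{thm:pw}]
By Poincar\'e duality, we may work with $\HH^1(K;\Q)$. Restriction to a finite-index subgroup is injective on rational cohomology. We may therefore replace $K$ by the intersection of all normal subgroups of $\pi$ of the same index, and so assume that $K$ is characteristic. Let $B\subseteq\HH^1(K;\Q)$ be the subspace of vectors with finite $\Mod_{g,*}$-orbit. The kernel $\Gamma$ of the action on $B$ has finite index in $\Mod_{g,*}$.

We first check that Theorem~\ref{thm:ivanov} applies to $\Gamma$. The group $\Torelli_{g,*}$ acts on the finite $p$-group $\pi/[K,K]K^p$, and it acts trivially on the Frattini quotient. By Burnside's theorem on such automorphisms, it acts through a $p$-group. It thus acts on $\HH^1(K;\F_p)$ through a $p$-group. The lattice $B_\Z=B\cap\HH^1(K;\Z)$ is a direct summand of $\HH^1(K;\Z)$, so $B_\Z/pB_\Z$ embeds in $\HH^1(K;\F_p)$. Since $p$ is odd, a finite subgroup of $\GL(B_\Z)$ acts faithfully on $B_\Z/pB_\Z$. Hence $\Torelli_{g,*}/(\Gamma\cap\Torelli_{g,*})$ is a $p$-group, and Theorem~\ref{thm:ivanov} gives $\HH^1(\Gamma;\Q)=0$.

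Identify $\pi$ with the point-pushing subgroup of $\Mod_{g,*}$, which acts on $\pi$ by inner automorphisms. Let $K_0=\Gamma\cap\pi$. Then $K\subseteq K_0$, and
\[B\subseteq\HH^1(K;\Q)^{\Gamma}=\HH^1(K_0;\Q)^{\Gamma}.\]
Consider the Hochschild--Serre spectral sequence of $K_0\lhd\Gamma$ with rational coefficients. The Euler class of the central extension $\Mod_g^1\to\Mod_{g,*}$ takes the value $\pm(2g-2)$ on the fundamental class of $\pi$. It therefore gives a permanent cycle $e$ that spans $E_2^{0,2}=\HH^2(K_0;\Q)\cong\Q$. Multiplication by $e$ is an isomorphism $E_2^{2,0}\to E_2^{2,2}$.

Let $\varphi\in E_2^{0,1}=\HH^1(K_0;\Q)^{\Gamma}$. Then $\varphi e\in E_2^{0,3}=0$, so $d_2(\varphi)e=d_2(\varphi e)=0$, and so $d_2(\varphi)=0$. Thus $\varphi$ is the restriction of a class in $\HH^1(\Gamma;\Q)=0$. We conclude that $B=0$.
\end{proof}

\begin{thebibliography}{GLLM}
\begin{footnotesize}
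\setlength{\itemsep}{1pt}

\bibitem[Br]{Bridson}
M. R. Bridson, Semisimple actions of mapping class groups on CAT(0) spaces, in \emph{Geometry of Riemann surfaces}, London Math. Soc. Lecture Note Ser. 368, Cambridge Univ. Press, 2010, 1--14.

\bibitem[BG]{BG}
R. M. Bryant and J. R. J. Groves, Finite presentation of abelian-by-finite-dimensional Lie algebras, \emph{J. London Math. Soc.} (2) 60 (1999), 45--57.

\bibitem[CEP]{CEP}
T. Church, M. Ershov, and A. Putman, On finite generation of the Johnson filtrations, \emph{J. Eur. Math. Soc.} 24 (2022), 2875--2914.

\bibitem[DP]{DP}
A. Dimca and S. Papadima, Arithmetic group symmetry and finiteness properties of Torelli groups, \emph{Ann. of Math.} (2) 177 (2013), 395--423.

\bibitem[EH]{EH}
M. Ershov and S. He, On finiteness properties of the Johnson filtrations, \emph{Duke Math. J.} 167 (2018), 1713--1759.

\bibitem[FM]{FM}
B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

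\bibitem[GLLM]{GLLM}
F. Grunewald, M. Larsen, A. Lubotzky, and J. Malestein, Arithmetic quotients of the mapping class group, \emph{Geom. Funct. Anal.} 25 (2015), 1493--1542.

\bibitem[Ha1]{HainTorelli}
R. Hain, Torelli groups and geometry of moduli spaces of curves, in \emph{Current topics in complex algebraic geometry}, MSRI Publ. 28, Cambridge Univ. Press, 1995, 97--143.

\bibitem[Ha2]{HainInf}
R. Hain, Infinitesimal presentations of the Torelli groups, \emph{J. Amer. Math. Soc.} 10 (1997), 597--651.

\bibitem[HS]{HS}
P. J. Hilton and U. Stammbach, \emph{A course in homological algebra}, 2nd ed., Springer, 1997.

\bibitem[Ho]{Holden}
A. Holden, Abelianizations of finite-index subgroups of the handlebody group, preprint 2026. arXiv:2607.07587.

\bibitem[HTT]{HTT}
R. Hotta, K. Takeuchi, and T. Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Birkh\"auser, 2008.

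\bibitem[I]{Ivanov}
N. V. Ivanov, Fifteen problems about the mapping class groups, in \emph{Problems on mapping class groups and related topics}, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006, 71--80.

\bibitem[J1]{J1}
D. Johnson, An abelian quotient of the mapping class group $\mathcal{I}_g$, \emph{Math. Ann.} 249 (1980), 225--242.

\bibitem[J2]{J2}
D. Johnson, The structure of the Torelli group. I, \emph{Ann. of Math.} (2) 118 (1983), 423--442.

\bibitem[J3]{J3}
D. Johnson, The structure of the Torelli group. III, \emph{Topology} 24 (1985), 127--144.

\bibitem[LL]{LL}
A. Landesman and D. Litt, Canonical representations of surface groups, \emph{Ann. of Math.} (2) 199 (2024), 823--897.

\bibitem[Lo]{Looijenga}
E. Looijenga, Prym representations of mapping class groups, \emph{Geom. Dedicata} 64 (1997), 69--83.

\bibitem[M]{Markovic}
V. Markovi\'c, Unramified correspondences and virtual properties of mapping class groups, \emph{Bull. Lond. Math. Soc.} 54 (2022), 2324--2337.

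\bibitem[P]{Putman}
A. Putman, A note on the abelianizations of finite-index subgroups of the mapping class group, \emph{Proc. Amer. Math. Soc.} 138 (2010), 753--758.

\bibitem[PW]{PW}
A. Putman and B. Wieland, Abelian quotients of subgroups of the mapping class group and higher Prym representations, \emph{J. Lond. Math. Soc.} (2) 88 (2013), 79--96.

\end{footnotesize}
\end{thebibliography}
\end{document}
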